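\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\vol{\operatorname{vol}}
\def\tr{\operatorname{tr}}
\newcommand{\voct}{v_{\mathrm{oct}}}
\newcommand{\vtet}{v_{\mathrm{tet}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Crossing number and alternating grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that changing widely separated crossings of a fine alternating square grid on the sphere produces a diagram of minimal crossing number. This confirms a 1992 suggestion of Adams et al.\ for grids that cover the sphere. The proof shows more generally that two diagrams of a link nearly coincide whenever the volume of the link is close to the octahedral upper bound for both.
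\end{abstract}

\maketitle

\section{Introduction}
A link diagram is \emph{minimal} if no diagram of the same link has fewer crossings. Tait's conjecture that reduced alternating diagrams are minimal was proved with the Jones polynomial by Kauffman \cite{Kau}, Murasugi \cite{Mur1}, and Thistlethwaite \cite{Thi1}. Polynomial invariants also determine the crossing numbers of adequate links and Montesinos links \cite{LT,Thi2}, of torus links \cite{Mur2}, and of certain Whitehead doubles \cite{KL}.

Adams et al.\ \cite{ABB} call a diagram \emph{$m$-almost alternating} if it is obtained from an alternating diagram by changing $m$ crossings. The changed crossings are its \emph{dealternators}. Every diagram is $m$-almost alternating for some $m$, so minimality can only be expected under a further hypothesis. They suggest that a diagram should be minimal when its dealternators are spread far apart in an alternating grid \cite[Open Problem (6)]{ABB}; the problem is recalled in recent work of Riley and Taylor \cite{RT}. Such a diagram is not adequate, and the span of its Jones polynomial is strictly less than its number of crossings. Lowrance and Spyropoulos \cite{LS} give conditions under which a diagram with one dealternator has the fewest crossings among almost alternating diagrams of the link, but their result does not compare it with arbitrary diagrams.

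In this paper, we prove the suggested statement for grids that cover the projection sphere. A \emph{flat sphere} $\Sigma$ is a two-sphere with a metric that is Euclidean away from finitely many cone points, each of angle $k\pi/2$ for some integer $k\geq 3$. The surface of a cube is an example. A \emph{grid} on $\Sigma$ is an edge-to-edge tiling by congruent squares that has the cone points among its vertices. We always rescale $\Sigma$ so that the squares have side length one. The midlines of the squares form a link projection with one crossing in each square, and an \emph{alternating grid diagram} is an alternating diagram with this projection. Its faces are squares, except that a cone point of angle $k\pi/2$ lies in a face with $k$ sides. Any grid can be subdivided to give arbitrarily fine grids on the same flat sphere.

\begin{theorem}
\label{thm:main}
For every flat sphere $\Sigma$ there are positive constants $R$, $\kappa$, and $c_0$ with the following property. Let $D$ be obtained from an alternating grid diagram on $\Sigma$ with $c\geq c_0$ crossings by changing $m\leq\kappa\sqrt{c}$ crossings. If the dealternators are at distance at least $R$ from one another and from the cone points, then $D$ is a minimal diagram of a hyperbolic link.
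\end{theorem}

A stronger separation makes the bound on $m$ unnecessary. The theorem also applies to knots, and the knots it produces are not adequate.

\begin{corollary}
\label{cor:far}
For every flat sphere $\Sigma$ there is a constant $A$ such that the following holds for all sufficiently large $c$. In an alternating grid diagram on $\Sigma$ with $c$ crossings, change any set of crossings at distance at least $Ac^{1/4}$ from one another and from the cone points. Then the resulting diagram is minimal.
\end{corollary}

\begin{corollary}
\label{cor:knots}
For every $m\geq1$ there are infinitely many non-adequate hyperbolic knots that have a minimal diagram obtained from an alternating grid diagram by changing $m$ crossings.
\end{corollary}

Our lower bound on crossing number comes from hyperbolic geometry. Let $\voct\approx3.6639$ be the volume of the regular ideal octahedron. If $D$ is a diagram of a hyperbolic link $L$ with $c(D)$ crossings, then its \emph{deficit} is
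$$\Delta(D)=\voct\,c(D)-\vol(S^3-L).$$
D.~Thurston \cite{DTh} shows that $\Delta(D)\geq0$. For the diagrams of Theorem \ref{thm:main} the deficit tends to infinity with $m$, so this inequality alone does not give minimality. We show instead that a small deficit nearly determines the diagram.

A \emph{passage} is a visit of the link to a crossing, so each crossing has two passages. A set $K$ of crossings of $D$ is \emph{connected} if $K$ together with the edges having both ends in $K$ is a connected graph. Let $N(K)$ be a regular neighborhood of this graph in the projection sphere. Suppose that $D'$ is another diagram of the oriented link $L$. We say that $K$ is \emph{common} to $D$ and $D'$ if there is an embedding of $N(K)$ into the projection sphere of $D'$, possibly orientation reversing, such that
\begin{enumerate}
\item the oriented projection of $D$ inside $N(K)$ is carried onto the oriented projection of $D'$ inside the image, and
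\item corresponding passages lie on the same component of $L$, and they occur in the same cyclic order along each component.
\end{enumerate}

\begin{theorem}
\label{thm:rigid}
There is an absolute constant $C$ with the following property. If $D$ and $D'$ are diagrams of the same hyperbolic link, each of deficit at most $E$, then there is a set $S$ containing all but at most $CE$ crossings of $D$ such that every connected subset of $S$ is common to $D$ and $D'$.
\end{theorem}

\begin{theorem}
\label{thm:volume}
For every flat sphere $\Sigma$ there are constants $R$, $C$, and $c_0$ with the following property. Let $D$ be obtained from an alternating grid diagram on $\Sigma$ with $c\geq c_0$ crossings by changing $m$ crossings at distance at least $R$ from one another and from the cone points. Then $D$ represents a hyperbolic link, and $\Delta(D)\leq C(m+\log c)$.
\end{theorem}

These two theorems imply that any competitor of $D$ agrees with $D$ outside a collection of small disks. Inside such a disk, two strands of $D$ cross only when their endpoints force them to, and so the competitor cannot save a crossing there.

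The use of nearly regular ideal polyhedra goes back to the Gromov--Thurston proof of Mostow rigidity \cite[Chapter 6]{WTh}. Sleator, Tarjan, and Thurston \cite{STT} use hyperbolic volume to solve a different combinatorial minimization problem exactly. Champanerkar, Kofman, and Purcell \cite{CKP} prove that $\Delta(D)=o(c(D))$ for many alternating diagrams that approach the square grid, and our proof of Theorem \ref{thm:volume} extends their double guts method, which uses ideas of Agol, to diagrams with dealternators.

The hypothesis that the grid covers the sphere is needed in our argument. A rectangular grid closed up along its boundary has on the order of $\sqrt c$ faces that are not squares, and its deficit is too large for our method. We do not settle the problem of \cite{ABB} for a piece of grid inside an arbitrary alternating diagram, nor for a bounded separation with $m$ proportional to $c$.

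In Section \ref{sec:oct}, we recall the octahedral decomposition of a link complement. Section \ref{sec:rigid} contains the proof of Theorem \ref{thm:rigid}, and Section \ref{sec:volume} contains the proof of Theorem \ref{thm:volume}. In Section \ref{sec:crossing}, we deduce Theorem \ref{thm:main} and its corollaries.

\section{The octahedral decomposition}
\label{sec:oct}
In this section and the next, $L$ is an oriented hyperbolic link, $X=S^3-L=\HH^3/\Gamma$, and $D$ is a diagram of $L$. Since $L$ is non-split, $D$ is connected and every component of $L$ has both an over-passage and an under-passage.

Each parabolic fixed point $a$ of $\Gamma$ is fixed by a unique positively oriented meridian $\mu_a$. Let $H_a$ be the horoball at $a$ on whose boundary $\mu_a$ translates by distance two. \emph{Standard coordinates} at $a$ are upper half-space coordinates in which $a=\infty$ and $\mu_a(z)=z+2$. We call the vertical coordinate the \emph{altitude}, so $H_a$ is the set of points of altitude at least one. By Shimizu's lemma, the horoballs of altitude at least two at distinct parabolic fixed points have disjoint interiors.

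Compactify each cusp of $X$ by a \emph{torus at infinity}, whose points are the ends of vertical geodesics. The function $\pm\operatorname{Im}z$ descends to a map $h$ from this torus to a circle $\mathbb{R}/\ell\ZZ$, where the sign is chosen so that $h$ increases by $\ell>0$ along a longitude. We call $h$ the \emph{height}. Its level sets are meridians, and it does not depend on the diagram.

Choose a \emph{north pole} above the projection sphere and a \emph{south pole} below it. The complement of the poles in $X$ decomposes into ideal octahedra, one for each crossing \cite{DTh,KKY}. We use the following features of this decomposition.
\begin{enumerate}
\item The \emph{axis} of the octahedron at a crossing is the crossing arc, which joins the over-strand to the under-strand. The other four vertices lie alternately at the north and south poles.
\item The octahedron is a union of four tetrahedra around its axis, one for each corner of a face at the crossing. The edge of a tetrahedron opposite the axis joins the poles through the corresponding face of $D$. The tetrahedra around this edge are the corners of that face.
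\item Each edge of $D$ determines two triangles with vertices on that edge and at the two poles. The octahedra at the ends of the edge are glued along these triangles.
\item In a lift of the octahedron, the two north vertices differ by the meridian at the over-strand vertex, and the two south vertices differ by the meridian at the under-strand vertex.
\end{enumerate}

A \emph{cell} is a lift of an octahedron to the universal cover of $X$. The ends of its axis are its \emph{cusp vertices}, and they determine parabolic fixed points. The group $\Gamma$ acts freely on the lifts of the poles. Send these lifts equivariantly to points of $\partial\HH^3$ that are not parabolic fixed points, and replace every tetrahedron by the straight, possibly degenerate, tetrahedron with the resulting vertices. Let $V_x$ be the sum of the signed volumes of the four tetrahedra at the crossing $x$.

\begin{lemma}
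\label{lem:degree}
Almost every point of $\HH^3$ is covered exactly once by the straight tetrahedra, counted with sign. In particular, $\sum_xV_x=\vol(X)$.
\end{lemma}
\begin{proof}
If the poles are sent to points of $\HH^3$, then the signed count is the degree of the straightening map. This map of the end compactification of $X$ is homotopic to the identity, so its degree is one. Two choices for the images of the poles give chains that differ by the boundary of a straight four-chain. The boundary of a straight four-simplex covers almost every point zero times, and so the count is independent of the choice.
\end{proof}

Let $O_0$ be the regular ideal octahedron with axis from $\infty$ to $0$ and remaining vertices $\pm1$ and $\pm i$. Let $\Lambda$ be the Lobachevsky function, and let $\vtet\approx1.0149$ be the volume of the regular ideal tetrahedron.

\begin{lemma}
\label{lem:oct}
Every crossing satisfies $V_x\leq\voct$. As $V_x$ tends to $\voct$, the four tetrahedra are positively oriented and the cell tends to $O_0$ up to isometry.
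\end{lemma}
\begin{proof}
If at most three of the tetrahedra have positive volume, then $V_x\leq3\vtet<\voct$. Otherwise their dihedral angles $\theta_i\in(0,\pi)$ along the axis sum to $2\pi$. An ideal tetrahedron with a dihedral angle $\theta$ has volume at most $2\Lambda(\theta/2)$, with equality only if its other two angles are equal. Since $\Lambda$ is strictly concave on $[0,\pi/2]$, we have $V_x\leq8\Lambda(\pi/4)=\voct$, with equality only for $O_0$. The last statement follows from the compactness of the space of angles.
\end{proof}

Fix a small $\varepsilon>0$, to be specified in Lemma \ref{lem:local}. A crossing $x$ and its cells are \emph{good} if $V_x\geq\voct-\varepsilon$. The axis of a good cell is a geodesic, and each of its ends is a point of a torus at infinity. We call this point the \emph{foot} of the corresponding passage $p$ and write $h(p)$ for its height.

Consider a good cell in standard coordinates at one of its cusp vertices, translated so that the other cusp vertex is $0$. By property (4), the cell is close to $O_0$. The center of $O_0$ has altitude one, so the horoballs $H_a$ and $H_b$ at the two cusp vertices are nearly tangent.

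\begin{lemma}
\label{lem:good}
The following statements hold if $\varepsilon$ is sufficiently small.
\begin{enumerate}
\item The sign of a good crossing is determined by the unordered pair of its cusp vertices.
\item An edge of $D$ between good crossings is alternating, and the height increases along it by an amount between $0.99$ and $1.01$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In $O_0$, the meridian at $0$ takes $i$ to $-i$ or takes $-i$ to $i$. Reversing the under-strand interchanges these cases and changes the sign of the crossing. Lift meridians to matrices of trace two. Then $\tr(\mu_a\mu_b)$ is close to $2+4i$ for one sign of crossing and close to $2-4i$ for the other, and this trace is symmetric in $a$ and $b$.

(2) Use standard coordinates at the strand containing the edge. The triangles belonging to an edge $e$ appear as a zigzag line that is invariant under the meridian. Let $\nu(e)$ and $\sigma(e)$ be the heights of its north and south vertices. At a good over-passage $p$, the incoming and outgoing zigzags share their north vertices, which have height approximately $h(p)$. Since the cell is positively oriented, their south vertices have heights approximately $h(p)-1$ and $h(p)+1$ respectively. The same holds at an under-passage with north and south interchanged.

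Hence $\sigma(e)-\nu(e)$ is close to $1$ if $e$ leaves a good over-passage or enters a good under-passage. It is close to $-1$ if $e$ leaves a good under-passage or enters a good over-passage. It follows that an edge between good crossings is alternating, and that the heights of its ends differ by approximately one.
\end{proof}

\section{Diagrams of small deficit}
\label{sec:rigid}
We first show that the cells near most crossings form an approximate regular tiling. We then show that the heights of these crossings recover their order along the link. Throughout this section $\Delta(D)\leq E$, and $C$ denotes an absolute constant whose value may change from line to line.

Let $\mathcal{T}$ be the tiling of $\HH^3$ generated by reflections in the faces of $O_0$. Choose $v_0>0$ so that whenever an isometry $g$ moves the center of $O_0$ by at most $10$, the octahedron $gO_0$ meets some tile of $\mathcal{T}$ in volume greater than $v_0$. Such a constant exists because a compact set meets only finitely many tiles.

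A good crossing is \emph{crowded} if a cell belonging to it meets the union of all other good cells in volume at least $v_0$. Fix a large integer $\rho$. A crossing is \emph{regular} if every crossing within $\rho$ edges of it is good and not crowded. A passage is regular if its crossing is, and an edge is regular if both of its ends are.

\begin{lemma}
\label{lem:count}
For fixed $\varepsilon$ and $\rho$, at most $CE$ crossings are not regular.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:degree} and \ref{lem:oct}, the numbers $\voct-V_x$ are non-negative and have sum $\Delta(D)$. Thus at most $E/\varepsilon$ crossings are not good. Let $n(y)$ be the number of good cells covering a lift of $y\in X$. By Lemma \ref{lem:degree}, the number $n(y)-1$ is at most the number of tetrahedra of the other cells that cover the same point. Therefore
$$\int_{\{n\geq2\}}n\leq2\int_X\max\{n-1,0\}\leq8\vtet E/\varepsilon.$$
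Each crowded crossing contributes at least $v_0$ to the left side. Finally, fewer than $4^{\rho+1}$ crossings lie within $\rho$ edges of a given one.
\end{proof}

\begin{lemma}
\label{lem:local}
There are absolute constants $\varepsilon$ and $\rho$ such that the following statements hold for every regular passage $p$ of $D$.
\begin{enumerate}
\item The faces at the crossing of $p$ have four sides.
\item No other passage of $D$ through a good crossing has height within $0.9$ of $h(p)$.
\item If $q$ is a passage through a good crossing of any diagram of $L$, and $h(q)$ is within $0.9$ of $h(p)$, then $p$ and $q$ have the same foot.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $\varepsilon\to0$ and $\rho\to\infty$. We suppress the index, pass to subsequences when necessary, and make all assertions for large index. Choose standard coordinates at the strand of $p$ so that a cell $O$ of $p$ has axis from $\infty$ to $0$. Then $O$ converges to $O_0$.

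Two good cells that share a face lie on opposite sides of it. Following a path of adjacent tiles from $O_0$ to a tile $T$ of $\mathcal{T}$, we therefore obtain a good cell $O(T)$ that converges to $T$ and is not crowded. This has the following consequence.
\begin{itemize}
\item[($*$)] A good cell whose limit meets $T$ in volume greater than $v_0$ is equal to $O(T)$.
\end{itemize}
In particular $O(T)$ does not depend on the path. Each edge of $\mathcal{T}$ lies in four tiles, so each edge of $O$ lies in four cells. Applied to the edges that join the poles, this proves (1).

The tiles with a vertex at $\infty$ have their opposite vertices at the points $j+ki$, where $j$ and $k$ are integers with $j+k$ even. Those of height zero are the translates of $O_0$ by the meridian. A passage as in (2) has a cell with axis from $\infty$ to a point $b$ such that $|\operatorname{Re}b|\leq1$ and $|\operatorname{Im}b|\leq0.9$. By the choice of $v_0$ and ($*$), this cell is $O(T)$ for a tile $T$ at $\infty$ of height zero. Hence it is a translate of $O$ by the meridian, which proves (2).

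For (3), let $b$ be a lift of the foot of $q$ with $|\operatorname{Re}b|\leq1$ and $|\operatorname{Im}b|\leq0.9$. Then $b$ is a parabolic fixed point, and $H_b$ converges to a horoball tangent to $H_\infty$. Thus $\mu_b$ converges to a parabolic isometry $g$ that moves the center of $O_0$ by less than $10$. By ($*$), the good cell $\mu_bO$ is equal to $O(T_1)$ for some tile $T_1$. Hence $gO_0=T_1$, so $g$ is a symmetry of $\mathcal{T}$. Applying ($*$) again gives $\mu_bO(T)=O(gT)$ for every fixed tile $T$.

A parabolic symmetry of $\mathcal{T}$ fixes a vertex $v$. Let $T$ be a tile at $v$, and join $T$ to $gT$ by a path of tiles at $v$. The corresponding cells share a vertex of the lifted decomposition, and $\mu_b$ fixes this vertex. Since the lifts of the poles have trivial stabilizers, it is a cusp vertex, and so it is $b$.

It follows that the limit of $H_b$ is the horoball at $v$ that passes through the centers of the tiles at $v$. The same description applies to $H_\infty$. Each of these horoballs lies in the interior of the union of the tiles at its center. Because they are tangent, some tile $T_2$ has both $v$ and $\infty$ as vertices, and these must be the ends of its axis. The height of $v$ is an integer of absolute value at most $0.9$. Therefore $O(T_2)$ is a translate of $O$ by the meridian, and $b$ is a lift of the foot of $p$.
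\end{proof}

From now on $\varepsilon$ and $\rho$ are fixed so that Lemmas \ref{lem:good} and \ref{lem:local} hold. The height can jump by an arbitrary amount along an edge that is not regular. The next proposition shows that these jumps cancel.

\begin{proposition}
\label{prop:order}
There is a set $Z$ of heights, of total measure at most $CE$, with the following properties.
\begin{enumerate}
\item Every height $t\notin Z$ is crossed by exactly one regular edge.
\item Let $K$ be a connected set of regular crossings. Let $e_1,\dots,e_k$ be distinct regular edges on one component of $L$ that start at crossings of $K$, and suppose that $e_i$ crosses a height $t_i\notin Z$. Then the cyclic order of the edges $e_i$ along the component agrees with the cyclic order of the heights $t_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Xi$ be the two-complex whose vertices are the passages, whose one-cells are the edges of $D$ and the crossing arcs, and whose two-cells are the faces of $D$. Collapsing the crossing arcs gives the projection sphere, so $H^1(\Xi;\ZZ)=0$.

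Represent each edge of $D$ by a path on a torus at infinity. This path is defined up to meridians, which do not affect heights. Homotope each crossing arc to a geodesic if its cusp vertices are distinct and into a torus at infinity otherwise, dragging the edges along with its endpoints.

Call a face \emph{irregular} if one of its corners is at a crossing that is not regular. By Lemma \ref{lem:local}(1), a face with a regular corner has four sides. Hence the irregular faces have at most $CE$ corners in total. The boundary of each irregular face lifts to a closed loop that visits a cyclic sequence of parabolic fixed points. Triangulating these polygons by diagonals gives at most $CE$ straight ideal triangles in $X$, each of area at most $\pi$.

Let $B_y$ be the union of the cusp neighborhoods of altitude at least $y$. By the coarea formula, there is a $y\in[6,12]$ such that the triangles meet $\partial B_y$ in curves of total length at most $CE$. Let $Z$ consist of the heights of the points on these curves, the heights crossed by regular edges of irregular faces, and the heights of the vertices of $\Xi$. Then $Z$ has measure at most $CE$.

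Fix $t\notin Z$. Let $A_t$ be the vertical annulus in $B_y$ at height $t$, running from a meridian on $\partial B_y$ to the torus at infinity. For a one-cell $e$ of $\Xi$, let $\omega(e)$ be its algebraic intersection number with $A_t$. For an edge of $D$, this is the signed number of times that it crosses the height $t$.

We claim that $\omega$ sums to zero around every irregular face. The lifted boundary of the face is a sum of boundaries of triangles and closed loops in the planes that cover the tori at infinity. The boundary of a triangle contributes zero because the triangle misses $A_t\cap\partial B_y$. A closed loop in a plane contributes zero because the lifts of a level set of $h$ are parallel lines. This proves the claim.

Moreover, $\omega$ vanishes on the crossing arc of a regular crossing. Indeed, the part of this arc between the horoballs of altitude two at its ends has length close to $2\log2$. It therefore penetrates any other horoball of altitude two to depth less than $\log3$. Thus the arc meets $B_y$ only in its two vertical ends, whose heights are not $t$.

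Define $\omega'$ to be zero on regular edges and equal to $\omega$ on all other one-cells. On the boundary of an irregular face we have $\omega'=\omega$, by the definition of $Z$. On the boundary of any other face $\omega'$ is identically zero. Hence $\omega'$ is a cocycle, and so $\omega'=\delta\psi$ for an integer-valued function $\psi$ on the passages.

The component of $L$ to which $t$ belongs crosses $t$ algebraically once, while $\omega'$ sums to zero along it. Since regular edges are increasing, this proves (1).

For (2), number the edges in their order along the component. Lift heights to $\mathbb{R}$ so that $e_1$ starts at height $0$ and each $t_i$ lies in $(0,\ell)$. Let $h_j$ be the height reached by following the component from the start of $e_1$ to the start of $e_j$. For each $t=t_i$, the function $\psi$ is constant on the passages through $K$. Hence this path crosses $t_i$ algebraically as many times as its regular edges do, namely once if $i<j$ and zero times if $i\geq j$. It follows that $t_{j-1}<h_j<t_j$ for $2\leq j\leq k$.
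\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $Z$ and $Z'$ be the sets given by Proposition \ref{prop:order} for $D$ and $D'$. For a regular edge $e$ of $D$ starting at the passage $p$, let $I(e)$ be the interval $(h(p)+\frac14,h(p)+\frac34)$. These intervals are disjoint by Lemma \ref{lem:local}(2). Call $e$ \emph{shared} if $I(e)$ contains a height $t(e)\notin Z\cup Z'$. All but $CE$ edges of $D$ are shared. Let $S$ be the set of crossings at which all edges are shared.

Let $e$ be a shared edge, and let $e'$ be the regular edge of $D'$ that crosses $t(e)$. By Lemma \ref{lem:good}(2), the initial heights of $e$ and $e'$ differ by less than $0.9$, and so do their terminal heights. By Lemma \ref{lem:local}(3), the corresponding ends of $e$ and $e'$ have the same feet.

A regular passage of either diagram is determined by its foot, and the foot at one end of a geodesic crossing arc determines the foot at the other end. We therefore obtain an injection $\varphi$ from $S$ to the regular crossings of $D'$. It matches the passages at $x$ with those at $\varphi(x)$, and it matches the incoming and outgoing edges of corresponding passages. By Lemma \ref{lem:good}(1), it preserves the signs of crossings.

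Let $K\subset S$ be connected. The edges at $K$ and at $\varphi(K)$ are alternating, so $\varphi$ either preserves over and under at every crossing of $K$ or interchanges them at every crossing of $K$. Since signs are preserved, $\varphi$ preserves all of the cyclic orders of half-edges in the first case and reverses all of them in the second. Hence $\varphi$ extends to an embedding of $N(K)$. Finally, apply Proposition \ref{prop:order}(2) to the edges leaving $K$ and to the edges leaving $\varphi(K)$. In both diagrams, the order of the passages along a component is the order of the heights $t(e)$ of their outgoing edges. Thus $K$ is common to $D$ and $D'$.
\end{proof}

\section{Volumes of grid diagrams}
\label{sec:volume}
Throughout this section, $D$ is a diagram as in Theorem \ref{thm:volume}, $X$ is the exterior of its link, and constants may depend on $\Sigma$. We take $R\geq20$ and assume that $c$ is large.

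We use the following theorem of Agol, Storm, and Thurston \cite{AST}, in the form stated in \cite[Section 4]{CKP}. The \emph{guts} of a manifold cut along a surface are the pieces that remain after the characteristic $I$-bundles and Seifert fibered pieces are removed.

\begin{theorem}[Agol--Storm--Thurston]
\label{thm:AST}
Let $Y$ be a hyperbolic three-manifold of finite volume containing an embedded essential surface. Then $\vol(Y)$ is at least the volume of the guts of $Y$ cut along the surface, taken in their hyperbolic metric with totally geodesic boundary.
\end{theorem}

Color the faces of $D$ black and white. Let $W$ be the white checkerboard surface, and let $M$ be $X$ cut along $W$. The boundary of $M$ consists of a double cover $\widetilde W$ of $W$ and one \emph{parabolic annulus} for each component of the link. The black faces are disks in $M$, and they cut $M$ into an upper ball and a lower ball; see \cite{Lac,FKP} for this kind of decomposition.

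The link passes from one ball to the other exactly along the alternating edges of $D$. Thus a black face meets the parabolic annuli once for each alternating edge in its boundary. On the boundary of the upper ball, the parabolic annuli appear as strips, one for each maximal overpass. Each strip joins the black faces adjacent to the two alternating edges at the ends of the overpass. The lower ball has the same description in terms of underpasses.

Let $G$ be the plane graph with a vertex in each black face and an edge through each crossing. Away from the dealternators, the black faces and strips on either ball form a copy of $G$. Near a dealternator, identify $G$ with $\ZZ^2$ so that the dealternator is the edge from $(0,0)$ to $(1,0)$. After a reflection, the overpass through the dealternator runs through the three crossings on the path
$$(0,1),\ (0,0),\ (1,0),\ (1,-1).$$
On the upper ball, these three edges are replaced by one strip from $(0,1)$ to $(1,-1)$. The black faces $(0,0)$ and $(1,0)$ each meet only two strips, and we call them \emph{product disks}. Suppressing these vertices of degree two at every dealternator gives a plane graph $G_+$ with $c-4m$ edges. The lower ball gives a graph $G_-$ in the same way. See Figure \ref{fig:graphs}.

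\begin{figure}[h]
$$\begin{tikzpicture}[scale=.85,thick]
\draw (-1,-1) grid (2,1);
\draw[line width=2.5pt,red] (0,0) -- (1,0);
\foreach \x in {-1,0,1,2} \foreach \y in {-1,0,1} \fill (\x,\y) circle (.08);
\draw (.5,-1.6) node{$G$};
\begin{scope}[xshift=4.7cm]
\draw (-1,-1) rectangle (2,1);
\draw (0,1) -- (1,-1);
\draw (1,1) -- (2,0);
\draw (-1,0) -- (0,-1);
\foreach \x in {-1,0,1,2} \foreach \y in {-1,1} \fill (\x,\y) circle (.08);
\fill (-1,0) circle (.08);
\fill (2,0) circle (.08);
\draw (.5,-1.6) node{$G_+$};
\end{scope}
\begin{scope}[xshift=9.4cm]
\draw (-1,-1) rectangle (2,1);
\draw (0,-1) -- (1,1);
\draw (1,-1) -- (2,0);
\draw (-1,0) -- (0,1);
\foreach \x in {-1,0,1,2} \foreach \y in {-1,1} \fill (\x,\y) circle (.08);
\fill (-1,0) circle (.08);
\fill (2,0) circle (.08);
\draw (.5,-1.6) node{$G_-$};
\end{scope}
\end{tikzpicture}$$
\caption{The graphs $G$, $G_+$, and $G_-$ in the rectangle $[-1,2]\times[-1,1]$. The dealternator is the thick edge. Six squares of $G$ are replaced by two triangles and two pentagons, and all remaining vertices keep degree four.}
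\label{fig:graphs}
\end{figure}

Every face of $G_\pm$ is bounded by a cycle, and two faces that meet do so in one vertex or one edge. These conditions are local, and they hold in the square lattice, near a cone point with $k\geq3$, and in Figure \ref{fig:graphs}. Hence $G_\pm$ is simple and $3$-connected. By Andreev's theorem \cite{And,BrS}, its medial graph is the one-skeleton of a right-angled ideal polyhedron $P_\pm$. The black faces of $P_\pm$ correspond to the vertices of $G_\pm$, and the white faces correspond to the faces of $G_\pm$.

\begin{proposition}
\label{prop:guts}
The link of $D$ is hyperbolic, and $\vol(X)\geq\vol(P_+)+\vol(P_-)$.
\end{proposition}
\begin{proof}
Let $\mathcal{I}$ be a regular neighborhood in $M$ of the parabolic annuli and the product disks. It is an $I$-bundle whose base is obtained from a collection of annuli by attaching one band for each product disk. Its horizontal boundary $F=\mathcal{I}\cap\widetilde W$ is a neighborhood of $\partial\widetilde W$ together with two arcs for each product disk. Let $M^\circ$ be the closure of $M-\mathcal{I}$, with the frontier of $\mathcal{I}$ as its parabolic locus. By the description above, $M^\circ$ is obtained topologically by gluing $P_+$ to $P_-$ along their black faces.

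The double $Y_\pm$ of $P_\pm$ along its white faces is hyperbolic with totally geodesic boundary. The double $Y$ of $M^\circ$ along $M^\circ\cap\widetilde W$ is the union of $Y_+$ and $Y_-$ along their boundaries. Since $Y_\pm$ is acylindrical, $Y$ is hyperbolic by Thurston's hyperbolization theorem. Theorem \ref{thm:AST} gives
\begin{equation}
\label{eq:double}
\vol(Y)\geq\vol(Y_+)+\vol(Y_-)=2\vol(P_+)+2\vol(P_-).
\end{equation}
The involution of $Y$ shows that $M^\circ$ is hyperbolic with totally geodesic boundary and has volume $\vol(Y)/2$. No component of the base of $\mathcal{I}$ is a disk, so the frontier of $\mathcal{I}$ is incompressible on both sides. It follows that $W$ is essential, that $M^\circ$ is the guts of $M$, and that every incompressible annulus in $M$ with boundary in $\widetilde W$ is either parallel into $\widetilde W$ or isotopic to a vertical annulus in $\mathcal{I}$. If $X$ is hyperbolic, then Theorem \ref{thm:AST} and Inequality \eqref{eq:double} give the stated bound.

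Since $M$ is a handlebody and $\widetilde W$ is incompressible, $X$ is irreducible. It is not Seifert fibered, because an essential surface in a Seifert fibered space has empty guts. It remains to show that an incompressible torus $T\subset X$ is boundary parallel.

Isotope $T$ to meet $\widetilde W$ minimally. The intersection is non-empty, and it cuts $T$ into annuli that are not parallel into $\widetilde W$. Those in the neighborhood of $W$ are vertical over curves in $W$. If $\gamma$ is such a curve, then each of its two lifts $\gamma_1$ and $\gamma_2$ to $\widetilde W$ is a boundary curve of an annulus in $M$. Thus both lifts can be isotoped into $F$.

Consider the product disk $(1,0)$ at some dealternator; the disk $(0,0)$ is symmetric. One of its two arcs in $\widetilde W$ is a lift $\alpha$ of the crossing arc belonging to the edge from $(1,0)$ to $(2,0)$. Let $\beta$ and $\beta'$ be the curves in $W$ that run around the black faces $(2,0)$ and $(3,0)$. Each passes through four half-twisted bands and so has two lifts. One lift $\beta_1$ of $\beta$ meets $F$ in a single arc $\tau$ transverse to $\alpha$, and the other lift $\beta_2$ misses $F$. The curve $\beta'$ crosses $\beta$ once, and both of its lifts miss $F$.

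Since $\gamma_1$ and $\gamma_2$ can be isotoped off $\beta_2$, the geometric intersection number of $\gamma$ and $\beta$ is zero. Hence $\gamma_1$ and $\gamma_2$ can also be isotoped off $\beta_1$. The curve $\beta_1$ meets the frontier of $F$ minimally: the arc $\tau$ is essential in $F$, and $\beta_1$ cannot be isotoped into $F$ because it crosses a lift of $\beta'$ once. Taking geodesic representatives of $\gamma_i$, $\beta_1$, and the frontier of $F$, we conclude that $\gamma_1$ and $\gamma_2$ can be isotoped within $F$ to miss $\tau$.

The arc $\tau$ projects to the cocore of the band of this product disk in the base of $\mathcal{I}$. Therefore every annulus of $T\cap M$ is vertical over a curve that can be isotoped off all of the bands, and so it is parallel to a parabolic annulus. The curves $\gamma$ are then parallel to $\partial W$, and $T$ is boundary parallel.
\end{proof}

We estimate the volume of $P=P_\pm$ with the variational principle of Rivin \cite{Riv}; see also \cite{BoS}. Let $v$ be a vertex of $P$ at which all four faces are quadrilaterals. An \emph{admissible flow} assigns a number $u(f,e)\in[-1,1]$ to each face $f$ not containing $v$ and each edge $e$ of $f$, subject to the following conditions.
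\begin{enumerate}
\item If the other face $f'$ at $e$ does not contain $v$, then $u(f,e)=-u(f',e)$. We call such an edge \emph{interior}.
\item If the other face at $e$ contains $v$, then $u(f,e)=1$.
\item If $f$ has $k$ sides, then $\sum_eu(f,e)=4-k$.
\end{enumerate}
Define
$$\Phi(u)=\Lambda\bigl(\tfrac\pi4(1+u)\bigr)+\Lambda\bigl(\tfrac\pi4(1-u)\bigr).$$
This function is even and concave on $[-1,1]$, and it satisfies $\Phi(u)\geq\voct/4-Cu^2$.

\begin{lemma}
\label{lem:flow}
For every admissible flow $u$, we have $\vol(P)\geq\sum_e\Phi(u(f,e))$, where the sum is over the interior edges.
\end{lemma}
\begin{proof}
Place $v$ at infinity. Each face $f$ not containing $v$ projects to a polygon inscribed in a circle of some radius $r_f$. Write the central angle of its edge $e$ as $\frac\pi2(1+u_0(f,e))$. Since $P$ is right-angled, $u_0$ is an admissible flow. Milnor's volume formula \cite[Chapter 7]{WTh} gives $\vol(P)=\sum_e\Phi(u_0(f,e))$. At an interior edge, the orthogonality of the circles gives $\tan\frac\pi4(1+u_0(f,e))=r_{f'}/r_f$, and so $\Phi'(u_0(f,e))=\frac\pi4(\log r_f-\log r_{f'})$. By concavity,
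$$\sum_e\Phi(u(f,e))-\vol(P)\leq\frac\pi4\sum_f\log r_f\sum_{e\subset f}\bigl(u(f,e)-u_0(f,e)\bigr)=0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Away from the dealternators, the one-skeleton of $P$ is the projection of $D$. Fix a point of $\Sigma$ that is not a cone point, and choose a crossing $v$ within distance $R$ of it and at distance at least $R/4$ from every dealternator.

Take a vector field on $\Sigma$ with a source of strength $4-k$ at each cone point of angle $k\pi/2$, a sink of strength $8$ at $v$, and no other divergence. The total strength is zero by the Gauss--Bonnet theorem. We may choose the field to be the standard radial field on disks about these points of radius comparable to $\sqrt c$, and to have length at most $C/r$ at distance $r$ from the nearest of them. To do so, work on $\Sigma$ scaled to unit area, cut off the radial fields, cancel the resulting smooth divergence by a field supported away from the sources and the sink, and then rescale.

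Let $u(f,e)$ be the flux out of the face $f$ of $D$ through its edge $e$. Conditions (1) and (3) hold for the projection of $D$. Each of the eight edges surrounding the four faces at $v$ subtends an angle $\pi/4$ at $v$, so it has flux one and condition (2) holds. No other edge that misses $v$ subtends a larger angle. Near a cone point, an edge subtends an angle of at most $\pi/2$ and has flux at most $|4-k|/k<1$ in absolute value. Elsewhere the flux is $O(1/\sqrt c)$. Thus $|u|\leq1$. Since $|u|\leq C/r$ at distance $r\geq1$, we also have $\sum u^2\leq C\log c$.

We now modify $u$ near each dealternator to obtain a flow on $P$. In Figure \ref{fig:graphs}, each triangle shares two vertices with a pentagon. Send one unit of flow from the triangle to that pentagon, half through each of the two corresponding black faces of $P$. The original flow through the boundary of the modified region has total zero and is at most $C/R$ on each edge. Since the region is connected and of bounded size, this flow extends across it without divergence and with values at most $C/R$. For large $R$, the sum of the two flows is admissible, and it satisfies $\sum u^2\leq C(m+\log c)$.

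The polyhedron $P$ has $c-4m$ vertices and $2(c-4m)-12$ interior edges. Lemma \ref{lem:flow} now gives
$$\vol(P_\pm)\geq\tfrac12\voct\,c-C(m+\log c),$$
and the theorem follows from Proposition \ref{prop:guts}.
\end{proof}

\section{Crossing number results}
\label{sec:crossing}
In this section, we prove Theorem \ref{thm:main} and its corollaries. The remaining ingredient is an elementary property of the projection of a grid.

\begin{lemma}
\label{lem:disk}
Let $U\subset\Sigma$ be a disk that contains at most one cone point and whose boundary is transverse to the projection of a grid. Then the number of crossings in $U$ is the number of pairs of strands in $U$ whose endpoints interlace on $\partial U$.
\end{lemma}
\begin{proof}
The strands are geodesics that cross at right angles. Suppose that a strand is closed, that a strand crosses itself, or that two strands cross twice. Then $U$ contains a disk bounded by geodesics with at most two corners, each of interior angle at least $\pi/2$. By the Gauss--Bonnet theorem, this disk has total curvature at least $\pi$. However, a single cone point has curvature at most $\pi/2$. Hence the strands are simple arcs that pairwise cross at most once, and two of them cross exactly when their endpoints interlace.
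\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The link is hyperbolic by Theorem \ref{thm:volume}. Let $D'$ be a diagram of the same link with $c(D')\leq c$. Then $\Delta(D')\leq\Delta(D)\leq C(m+\log c)$. Given $\eta>0$, we may choose $\kappa$ small and $c_0$ large so that the set $S$ of Theorem \ref{thm:rigid} omits at most $\eta\sqrt c$ crossings.

Consider the union of the closed squares of the grid whose crossings are not in $S$. Each of its components has diameter at most $2\eta\sqrt c$. For $\eta$ sufficiently small in terms of $\Sigma$, each component lies in a small disk containing at most one cone point. Add to each component those of its complementary regions that lie in this disk, and call the maximal sets so obtained \emph{islands}. The islands are disjoint and do not separate the sphere, so the complement of their union is connected. Therefore the crossings outside the islands form a connected subset $K$ of $S$.

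The complement of $N(K)$ is a union of disks. Each of them lies in a single face of $D$ or in the union of the faces that surround the vertices of a single island. In either case it contains at most one cone point.

By Theorem \ref{thm:rigid}, the set $K$ is common to $D$ and $D'$. The complement of the image of $N(K)$ is also a union of disks, one for each boundary circle. Let $U$ and $U'$ be corresponding disks. A strand that leaves $N(K)$ returns at the next passage through $K$ along its component. Because the cyclic orders of these passages agree, the strands of $D$ in $U$ and the strands of $D'$ in $U'$ join the same pairs of boundary points. Strands with interlacing endpoints must cross. By Lemma \ref{lem:disk}, the disk $U'$ contains at least as many crossings as $U$. Adding over all of the disks gives $c(D')\geq c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:far}]
The disks of radius $Ac^{1/4}/2$ about the dealternators are disjoint, and $\Sigma$ has area $c$. Hence $m\leq C\sqrt c/A^2$. For large $A$ and $c$, the hypotheses of Theorem \ref{thm:main} hold.
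\end{proof}

The grids obtained by dividing each square into $n^2$ smaller squares have many components. The following example uses the Goldberg--Coxeter construction \cite{DD} to produce fine grids with one component.

\begin{example}
\label{ex:knots}
The standard projection of the knot $8_{18}$ has eight triangular faces and two quadrilateral faces. Gluing one unit square for each crossing gives a grid on a flat sphere $\Sigma$. The charts of $\Sigma$ differ by rotations through multiples of $\pi/2$ and by translations in $\ZZ[i]$. For each positive integer $b$, the lattice $(1-bi)^{-1}\ZZ[i]$ is invariant under these maps and contains $\ZZ[i]$. It therefore defines a grid on $\Sigma$ with $8(1+b^2)$ squares. The lines of this grid in the direction $1+bi$ are exactly the lines in that direction through points of $\ZZ[i]$.

Let $\widehat\Sigma$ be the four-fold branched cover of $\Sigma$ whose squares are the original squares together with a choice of one of the four coordinate directions. The horizontal midlines of $\widehat\Sigma$ correspond to the oriented components of the original projection, so there are two of them. Likewise, the midlines of the new grid in the direction $1+bi$ on $\widehat\Sigma$ correspond to the oriented components of the new projection.

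The vertical strips of $\widehat\Sigma$ are cylinders of width one and circumference $16$. If $16$ divides $b$, then the shear $(x,y)\mapsto(x,y+bx)$ fixes the boundary of each cylinder and so defines a homeomorphism of $\widehat\Sigma$. It takes the first family of midlines to the second. Hence the new grid is the projection of a knot.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
Fix $m$. Every sufficiently fine grid from Example \ref{ex:knots} has $m$ crossings satisfying the hypotheses of Theorem \ref{thm:main}. Changing them gives minimal diagrams of hyperbolic knots with arbitrarily large crossing number.

In the alternating diagram, the circles of the all-$A$ state are the boundaries of the faces of one color. Changing a crossing merges the two circles at that crossing into one circle that touches itself there. Thus the new diagram is not adequate. Thistlethwaite \cite{Thi2} proves that every minimal diagram of an adequate link is adequate, and so none of these knots is adequate.
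\end{proof}

\end{document}
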